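\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\tr}{\mathsf T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The width of four-dimensional branched polymers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A four-dimensional branched polymer of $n$ monomers is predicted to have size $n^{5/12}$. We prove this for hard-sphere polymers with centres in $\R^2\times\T$, where $\T$ is the triangular lattice and size is measured along $\T$. The width divided by $n^{5/12}$ converges in distribution and in all moments. The limit law is given by the boundary thermodynamic Bethe ansatz equation of the Lee--Yang model, and its mean is explicit. The same law governs the width of three-dimensional directed animals.

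\smallskip
\noindent\textbf{Keywords.} Branched polymers, dimensional reduction, critical exponents, hard hexagons, directed animals, Yang--Lee edge.
\end{abstract}
\maketitle

\section{Branched polymers in four dimensions}

\subsection{Introduction}
In 1981 Parisi and Sourlas predicted that branched polymers in $d$ dimensions share their critical exponents with the Yang--Lee edge in $d-2$ dimensions~\cite{PS}. Two exponents are of particular interest. The volume of the space of polymers with $n$ monomers should grow like $n^{-\theta}z_c^{-n}$, and a random such polymer should have size $n^\nu$.

Brydges and Imbrie proved an exact dimensional reduction formula and deduced that $\theta=3/2$ and $\nu=1/2$ when $d=3$~\cite{BI,BI2}. Kenyon and Winkler found a direct approach to the case $d=3$, and asked what random polymers look like in the scaling limit~\cite{KW}. Helmuth extended their approach to every dimension and described the law of the codimension two projection of a polymer~\cite{H}. Above eight dimensions, spread-out lattice models have the mean-field exponents $\theta=5/2$ and $\nu=1/4$~\cite{HS}.

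Between these cases, exact values are predicted only for $d=4$:
\[
\theta=11/6,\qquad \nu=5/12.
\]
The first value can be read off from Baxter's free energy for hard hexagons~\cite{Baxter,Dhar}. The second was conjectured in~\cite{BI} on the basis of hyperscaling, and we know of no proof of it for any model of branched polymers. This article proves that $\nu=5/12$, and identifies the scaling limit of the width, for the Brydges--Imbrie model with two of its four coordinates restricted to the triangular lattice.

The proof has three steps. Dimensional reduction shows that the law of the width is encoded by the free energy of hard hexagons at negative activity on a strip. The transfer matrices of the strip satisfy a functional equation, which we solve with estimates that remain uniform near the critical point. Finally, a correlation decay estimate allows the passage from generating functions to polymers of a fixed size.

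Three limitations should be stated. The fully continuous model, which reduces to hard disks, remains open. We obtain no information on the extent of the polymer in its two continuous directions. The limit law has a positive mean, but we do not prove that it has no atom at zero.

\subsubsection{Related literature}
The algebraic ingredients come from the theory of solvable models. The face weights are those of~\cite{Baxter,FB}, and the functional equation on a cylinder is due to Baxter and Pearce~\cite{BP}. Double-row transfer matrices originate in~\cite{Sk,BPO}. The ones used here, with their functional equation, appear in the work of Bajnok, el Deeb and Pearce~\cite{BDP}; we include a short derivation to fix the normalization.

Such equations have been used to compute surface free energies~\cite{OPB} and to derive thermodynamic Bethe ansatz equations~\cite{Z,LMSS,DPTW,BDP}. Those derivations take the location of the zeros of the eigenvalues as an input, and here this has to be proved. The additional unknown $\delta$ in our equation corresponds to the active singularity found in~\cite{DPTW}. The bulk free energy is recovered along the way. It is Baxter's, and its singularities are well studied~\cite{Joyce,AJJMM}. Neither it nor the resulting value of $\theta$ is claimed as new.

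\subsubsection{Structure of this article}
The rest of this section defines the model and states the main result. Section~\ref{sec:strip} derives the functional equation, and Section~\ref{sec:solve} solves it. The main result is proved in Section~\ref{sec:proof} and applied to directed animals in Section~\ref{sec:app}.

\subsubsection{Notation and conventions}
We write $[n]=\{1,\dots,n\}$ and $a_+=\max(a,0)$. Matrix transposition, without conjugation, is denoted by $\tr$. The positive constants $c$ and $C$ may change from line to line. They do not depend on the parameters $n$, $N$, $W$ and $K$ introduced below.

\subsection{The model and its dimensional reduction}
Let $\T=\{(j+k/2,\,k\sqrt3/2):j,k\in\Z\}$. The \emph{column} of a site is twice its first coordinate. A \emph{branched polymer on $[n]$} consists of a tree $T$ on $[n]$ and points $x_i=(w_i,y_i)\in\R^2\times\T$, taken modulo translations, such that
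\begin{enumerate}
\item $\|x_i-x_j\|_2=3/2$ if $ij\in T$,
\item $\|x_i-x_j\|_2>3/2$ if $ij\notin T$ and $i\ne j$.
\end{enumerate}
Any diameter in $(1,\sqrt3)$ would serve as well as $3/2$. A polymer is determined by $T$, by $y=(y_i)$, and by the directions of the vectors $w_i-w_j$, $ij\in T$. Volume is defined using counting measure for $T$ and $y$, and the uniform probability measure on the circle for each direction.

Let $n!\,b_n$ be the total volume, and let $\PP_n$ and $\EE_n$ refer to normalized volume. The \emph{span} $\Delta$ is the difference between the largest and smallest columns of the $y_i$. Thus $\Delta/2$ is the width of the polymer in the first lattice direction, and $\Delta\le 2n$. Put
\[
F=\sum_n b_nz^n,\qquad S=\sum_n b_n\EE_n[\Delta]z^n,\qquad
\Phi_W=\sum_n b_n\EE_n[(\Delta-W)_+]z^n .
\]
These series converge for small $z$, since $n!\,b_n\le 7^{n-1}n^{n-2}$.

For finite $\Lambda\subset\T$ let $Z_\Lambda=\sum_I(-z)^{|I|}$, where $I$ runs over the subsets of $\Lambda$ with no two adjacent sites. This is the \emph{hard hexagon} partition function at activity $-z$.

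\begin{proposition}\label{prop:DR}
As formal power series,
\[
-\log Z_\Lambda=\sum_n b_nz^n\,\EE_n[\text{number of translates of $y$ contained in $\Lambda$}].
\]
\end{proposition}
\begin{proof}
We follow~\cite{KW,H}. Fix $y$, and let $G(y)$ be the graph on $[n]$ whose edges are the pairs with $\|y_i-y_j\|_2\le1$. The $w_i$ form a planar polymer on $G(y)$, with the positive radii $(9/4-\|y_i-y_j\|_2^2)^{1/2}$. The invariance lemma~\cite{KW,MP} says that, whatever the radii, the volume of these planar polymers in our normalization is $(-1)^{n-1}\sum_H(-1)^{|H|}$. Here $H$ runs over the connected spanning subgraphs of $G(y)$, and $|H|$ is the number of edges. The result is now Mayer's expansion of $\log Z_\Lambda$.
\end{proof}

Each column contains one site for every two rows. Hence, for small $z$, the limit of $-\log Z_\Lambda$ per pair of rows on a long strip of $W$ columns is
\begin{equation}\label{eq:GW}
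G_W:=\sum_n b_n\EE_n[(W-\Delta)_+]z^n=WF-S+\Phi_W .
\end{equation}

\subsection{The main result}\label{sec:main}
The limit law is described by an integral equation. Define
\[
E(u)=\frac{\sin(\pi u/3)+\sqrt3/2}{\sin(\pi u/3)-\sqrt3/2},\qquad
k=\frac{E'}{E},\qquad \beta(u)=\frac{E(u)}{E(u+\frac12)E(u-\frac12)},
\]
and let $\cC=\frac74+i\R$, oriented upwards. Given $r,\delta\in\C$ and a bounded continuous function $L$ on $\cC$, put
\[
Y(u)=e^{r\sin(\pi u/3)}\beta(u)\frac{E(u-\frac32)}{E(u-\frac32+\delta)}
\exp\Big(\frac1{2\pi i}\int_\cC k(u-v)L(v)\,dv\Big).
\]
We will show that if $|\arg r|<2\pi/9$ and $|r|$ is large, then the equations
\begin{equation}\label{eq:TBA}
L=\log(1+1/Y)\ \text{ on }\cC,\qquad Y(5/2)=-1
\end{equation}
have exactly one solution with $\|L\|_\infty,|\delta|<1/8$. In terms of this solution, define
\[
\varphi(r)=r\Big(\sin\frac{\pi(1+2\delta)}6-\frac12-\frac1{6i}\int_\cC\cos\frac{\pi(2-v)}3\,L(v)\,dv\Big).
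\]

\begin{theorem}\label{thm:main}
Let $\alpha=4\sqrt3\cdot5^{-5/8}$. Under $\PP_n$, the variable $\alpha n^{-5/12}\Delta$ converges in distribution and in all moments to a random variable $\Delta_\infty$ with
\[
\EE\Delta_\infty=2(3-\sqrt3)\frac{\Gamma(1/6)}{\Gamma(7/12)}.
\]
Its law is determined by the following formula, valid for $a>0$ and all sufficiently large $\zeta_0$:
\begin{equation}\label{eq:law}
\EE(\Delta_\infty-a)_+=\frac{48\,\Gamma(1/6)}{5a}\cdot\frac1{2\pi i}\int_{\zeta_0-i\infty}^{\zeta_0+i\infty}\varphi(a\zeta^{5/12})e^\zeta\,d\zeta .
\end{equation}
Moreover $\PP_n(\Delta>an^{5/12})\le Ce^{-ca^{12/7}}$ for all $n$ and $a>0$.
\end{theorem}

The diameter of $\{y_1,\dots,y_n\}$ is comparable to the largest of its widths in the three lattice directions. Its $j$th moment is therefore of exact order $n^{5j/12}$ for every $j\ge1$. Together with~\eqref{eq:bn} below, the theorem confirms the hyperscaling relation $\theta=1+(d-2)\nu$ for this model.

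\section{Hard hexagons on a strip}\label{sec:strip}

\subsection{Face operators}
For $K>0$ put $p=e^{-2\pi K/5}$, $x=e^{-2\pi/K}$, and
\[
s(u)=\sin\frac{\pi u}5\prod_{n\ge1}\Big(1-2p^n\cos\frac{2\pi u}5+p^{2n}\Big).
\]
This theta function is odd, satisfies $s(5-u)=s(u)$, and has simple zeros on $5\Z+iK\Z$. By Jacobi's transformation, $s(u)$ is a constant multiple of
\begin{equation}\label{eq:jacobi}
x^{(u-5/2)^2/10}f(x^u),\qquad f(w)=\prod_{n\ge0}(1-x^{5n}w)(1-x^{5n+5}/w).
\end{equation}
Write $s_1=s(1)$, $s_2=s(2)$ and $R=s_1/s_2$. The activity is parametrized by
\[
z=R^5=x f(x)^5/f(x^2)^5 .
\]
A case of Weierstrass's three-term identity is
\begin{equation}\label{eq:three}
A(u):=\frac{s(2+u)s(2-u)}{s_2^2}=\frac{s(1+u)s(1-u)}{s_1^2}+\frac{s(u)^2}{s_1s_2}.
\end{equation}
Define $B(u)=s(u)/s_2$ and
\[
\omega_1=\frac{s(1+u)}{s_1},\quad\omega_2=\frac{i\,s(u)}{\sqrt{s_1s_2}},\quad
\omega_3=\frac{s(2+u)}{s_2},\quad\omega_4=\frac{s(1-u)}{s_1},\quad\omega_5=\frac{s(2-u)}{s_2}.
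\]

Let $\cP_n$ have as basis the sequences $(\sigma_0,\dots,\sigma_n)$ of zeros and ones with $\sigma_0=1$ and no two consecutive ones. The \emph{face operator} $X_j(u)$ changes only $\sigma_j$. It acts by the matrix $\big(\begin{smallmatrix}\omega_1&\omega_2\\ \omega_2&\omega_4\end{smallmatrix}\big)$ if $\sigma_{j-1}+\sigma_{j+1}=0$, and by the scalar $\omega_3$ or $\omega_5$ if this sum is $1$ or $2$, respectively. These operators are symmetric, and $X_i$ commutes with $X_j$ if $|i-j|\ge2$. Since $\sigma_0=1$, the operator $X_1$ is diagonal.

The weights are those of the $A_4$ model with crossing parameter $3\pi/5$, with heights $1,4$ read as $1$ and heights $2,3$ read as $0$. They satisfy the Yang--Baxter equation~\cite{Baxter,FB}:
\begin{equation}\label{eq:YB}
X_j(u)X_{j+1}(u+v)X_j(v)=X_{j+1}(v)X_j(u+v)X_{j+1}(u).
\end{equation}

Two insertion maps will be needed. The map $I_j\colon\cP_n\to\cP_{n+2}$ replaces the entry $\sigma_{j-1}=a$ by a linear combination of words $aba$. The coefficients of $000$, $010$, $101$ are $1$, $iR^{-1/2}$, $-iR^{1/2}$. The map $J_j\colon\cP_n\to\cP_{n+1}$ inserts one entry between $\sigma_{j-1}$ and $\sigma_j$. The coefficients of the resulting words $000$, $010$, $100$, $001$ are $R^{-1/2}$, $i$, $R^{1/2}$, $R^{1/2}$.

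\begin{lemma}\label{lem:fusion}
For all $u$,
\begin{align}
X_j(u)X_{j+1}(u-2)I_j&=-A(u)I_{j+1},&X_{j+1}(u)X_j(u-2)I_{j+1}&=-A(u)I_j,\label{eq:I}\\
X_j(u-2)X_{j+1}(u)J_j&=B(u)J_{j+1}X_j(u-1),&X_{j+1}(u-2)X_j(u)J_{j+1}&=B(u)J_jX_j(u-1).\label{eq:J}
\end{align}
\end{lemma}
\begin{proof}
The identities are local, and those on the right are mirror images of those on the left. Write $\omega_l'=\omega_l(u-2)$ and $\omega_l''=\omega_l(u-1)$. The symmetries of $s$ give
\[
(\omega_1',\dots,\omega_5')=\big(-\omega_1,\ -iR^{-1/2}\omega_3,\ iR^{1/2}\omega_2,\ R^{-1}\omega_5,\ R\omega_4\big)(-u).
\]
Entry by entry, this says that $X_{j+1}(u-2)I_j=-X_j(-u)I_{j+1}$. By~\eqref{eq:three} we have $X_j(u)X_j(-u)=A(u)$, and~\eqref{eq:I} follows.

Next, $X_j(2)=J_jJ_j^\tr$ and $J_j^\tr$ is surjective. Hence~\eqref{eq:YB} shows that the left side of the first identity in~\eqref{eq:J} takes values in the range of $J_{j+1}$. It is therefore enough to compare the entries whose output has $\sigma_{j+1}=0$. There are seven:
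\begin{gather*}
\omega_3\omega_3'=B\omega_5'',\qquad R\omega_1\omega_3'=B\omega_3'',\qquad
R\omega_2\omega_1'=B\omega_2'',\qquad\omega_2\omega_2'=B\omega_4'',\\
\omega_3\omega_1'+iR^{1/2}\omega_5\omega_2'=RB\omega_3'',\qquad
\omega_1\omega_1'+iR^{1/2}\omega_3\omega_2'=B\omega_1'',\\
\omega_1\omega_2'+iR^{1/2}\omega_3\omega_4'=RB\omega_2''.
\end{gather*}
The first four are immediate. The last three are~\eqref{eq:three} at $u-2$, $u$ and $u+2$.
\end{proof}

\subsection{The double-row transfer matrix}
Fix $N\ge3$, and let
\[
M(u)=X_N(u)\cdots X_1(u)X_1(u)\cdots X_N(u).
\]
Let $D(u)$ be the block of $M(u)$ whose rows and columns have $(\sigma_N,\sigma_{N+1})=(1,0)$. Define $u_j=\frac52+ijK/2$ for $j=0,1$, and
\[
P(u)=\frac{R\,s(2u-3)^2}{s(2u+1)s(2u-2)},\qquad h(u)=\frac{s_2\,s(u+1)}{s(1-u)s(2-u)}.
\]

\begin{proposition}\label{prop:Y}
The matrices $D(u)$ commute. If $\lambda(u)$ is their eigenvalue on a common eigenvector, then $Y=Ph^{2N}\lambda$ satisfies
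\begin{equation}\label{eq:Y}
Y(u+1)Y(u-1)=1+Y(u),\qquad Y(u_0)=Y(u_1)=-1.
\end{equation}
\end{proposition}
\begin{proof}
On $\cP_{N+2}$ put $Q(u,v)=M(u)X_{N+1}(u+v)M(v)$. Applying~\eqref{eq:YB} $N$ times gives
\begin{equation}\label{eq:Q}
Q(u,v)=U_N\cdots U_1\,X_1(u+v)\,\tilde U_1\cdots\tilde U_N,
\end{equation}
where $U_j=X_j(u)X_{j+1}(v)$ and $\tilde U_j=X_{j+1}(u)X_j(v)$. Moving $X_{N+1}(u-v)$ through this product with~\eqref{eq:YB}, we obtain
\[
X_{N+1}(u-v)Q(u,v)=Q(v,u)X_{N+1}(u-v).
\]
For $a\in\{0,1\}$ let $Q_a$ be the block of $Q$ on sequences ending in $1,0,a$. As $X_{N+1}$ is a scalar on these sequences, $Q_a$ is symmetric in $u$ and $v$.

Now split $M(u)X_{N+1}(u+v)M(v)$ according to the intermediate value of $\sigma_N$. With weights evaluated at $u+v$, there is a matrix $D_*$ such that
\[
Q_1=\omega_5D(u)D(v)+\omega_3D_*,\qquad Q_0=\omega_3D(u)D(v)+\omega_1D_* .
\]
Therefore
\begin{equation}\label{eq:DD}
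(\omega_1\omega_5-\omega_3^2)D(u)D(v)=\omega_1Q_1-\omega_3Q_0 .
\end{equation}
By~\eqref{eq:three} at $u+v+2$, the scalar on the left is $-R\,s(u+v)s(u+v-1)/s_2^2$. It is generically nonzero, so the $D(u)$ commute.

Take $v=u-2$. Insert~\eqref{eq:I} and the transposes of~\eqref{eq:J} into~\eqref{eq:Q}. Since $X_1I_1=\omega_5I_1$ and $J_1^\tr X_1=\omega_3J_1^\tr$, this gives
\[
QI_{N+1}=\omega_5A(u)^{2N}I_{N+1},\qquad J_{N+1}^\tr Q=\omega_3B(u)^{2N}M(u-1)J_{N+1}^\tr .
\]
Thus $Q_1=\omega_5A(u)^{2N}$ and $Q_0=\omega_3B(u)^{2N}D(u-1)$. Substitute these in~\eqref{eq:DD}, replace $u$ by $u+1$, and divide by the first term on the right. The result is
\[
\frac{R^2s(2u)s(2u-1)}{s(2u+1)s(2u-2)}\,\frac{\lambda(u+1)\lambda(u-1)}{A(u+1)^{2N}}=1+Y(u).
\]
The left side vanishes at $u_0$ and $u_1$. It equals $Y(u+1)Y(u-1)$, because its first factor is $P(u+1)P(u-1)$ and $h(u+1)h(u-1)=-1/A(u+1)$.
\end{proof}

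\subsection{The leading eigenvalue at small activity}

\begin{lemma}\label{lem:small}
Fix $N\ge3$ and put $W=2N-5$. As $K\downarrow0$, the $D(u)$ have a common eigenvector with the following properties.
\begin{enumerate}
\item $Y$ has period $iK$, and $1/Y=O(x)$ on the line $\Re u=\frac74$.
\item Modulo $iK$, the only zeros of $\lambda$ in $\frac34\le\Re u\le\frac{11}4$ are two simple zeros $u_j-\delta_j$, with $\delta_j=o(K)$.
\item $G_W(z)=-\log(-R^{2N}\lambda(2)/z)$.
\end{enumerate}
The implicit constants here may depend on $N$.
\end{lemma}
\begin{proof}
Writing out the products gives $D=V^\tr V$. The columns of $V$ are indexed by sequences $\sigma$ with $\sigma_0=\sigma_N=1$, and its rows by sequences $\mu=(\mu_0,\dots,\mu_N)$ with $\mu_0=\mu_N=0$. The entry $V_{\mu\sigma}$ is a product of $N$ weights, the $j$th being the weight for changing $\sigma_j$ to $\mu_{j-1}$ between the neighbours $\sigma_{j-1}$ and $\mu_j$. Suppose that it contains $n_l$ factors $\omega_l$, and that $\sigma$ and $\mu$ have $m$ ones in total, apart from $\sigma_0$ and $\sigma_N$. Then
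\begin{equation}\label{eq:count}
n_2+2n_4=n_3+2n_5=m+1 .
\end{equation}

Put $w=x^u$. By~\eqref{eq:jacobi} and~\eqref{eq:count}, $D=x^{N(u^2-3u)/5}\hat D(w)$, where $\hat D=\hat V^\tr\hat V$ is formed with the weights
\[
(\hat\omega_1,\dots,\hat\omega_5)=\Big(\frac{f(xw)}{f(x)},\ \frac{i\sqrt x f(w)}{\sqrt{f(x)f(x^2)}},\ \frac{f(x^2w)}{f(x^2)},\ \frac{f(w/x)}{f(1/x)},\ \frac{f(x^3w)}{f(x^3)}\Big).
\]
On the strip in (2) these are, up to factors $1+o(1)$,
\[
1,\quad i\sqrt x,\quad 1,\quad w-x,\quad 1-x^2/w .
\]
Let $\gamma=\max(x^{1/2},x^3/|w|)$. The entry of $\hat V$ with $m=0$ is $i\sqrt x+o(\gamma)$. The entry with $m=1$ and $\mu_1=1$ is $x^3/w+o(\gamma)$.

Every other entry is $o(\gamma)$. Indeed, for $\Re u\le2$ equation~\eqref{eq:count} bounds an entry by $O(x^{3(m+1)/8})$. For $\Re u\ge2$ it bounds an entry by $O(x^{(m+1)/2-n_5(\Re u-2)})$. This is $O(x)$ for the remaining entries with $m=1$, as they have $n_5=0$, and it is $O(x^{3(3-\Re u)/2})$ if $m\ge2$.

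Consequently, if $\psi_0$ is the basis vector $(1,0,\dots,0,1)$, then uniformly on the strip
\[
\hat D(w)=(x^6/w^2-x)\,\psi_0\psi_0^\tr+o(\gamma^2).
\]
In particular $D(2)$ has a simple dominant eigenvalue, with eigenvector $\psi_0+o(1)$. By commutativity this is a common eigenvector. The corresponding eigenvalue of $\hat D$ is holomorphic in $w\ne0$, and equals $x^6/w^2-x+o(\gamma^2)$ on the strip. Rouch\'e's theorem shows that its zeros there are $\pm x^{5/2}(1+o(1))$, which is (2).

Next,~\eqref{eq:jacobi} gives
\[
x^{(u^2-3u)/10}h(u)=\frac{f(x^2)f(xw)}{wf(x/w)f(x^2/w)},\qquad
P(u)=\frac{x^4f(x)f(w^2/x^3)^2}{w^2f(x^2)f(xw^2)f(w^2/x^2)}.
\]
Thus $Y$ is a function of $w$, and $|Y|\sim x^{3/2-2N}$ on $\Re u=\frac74$. This proves (1).

Finally, at $u=2$ the weights are $(R^{-1},iR^{-1/2},R,-1,0)$. Place $\mu_j$ at horizontal position $j$ and $\sigma_j$ at position $j+\frac12$, in neighbouring rows of $\T$. By~\eqref{eq:count}, $V_{\mu\sigma}=R^{-N}(iR^{5/2})^{m+1}$ if no two ones are adjacent in $\T$, and $V_{\mu\sigma}=0$ otherwise. The unconstrained sites are $\sigma_2,\dots,\sigma_{N-2}$ and $\mu_2,\dots,\mu_{N-1}$, and they fill $2N-5$ columns. Hence
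\[
\psi_0^\tr D(2)^l\psi_0=(-zR^{-2N})^lZ_\Lambda,
\]
where $\Lambda$ consists of $2l-1$ rows of the strip. Letting $l\to\infty$ gives (3).
\end{proof}

\section{Solution of the functional equation}\label{sec:solve}

\subsection{Elliptic building blocks}
Modulo $6$, the function $E$ has simple poles at $1,2$ and simple zeros at $-1,-2$. Since $E(u)=-\cot\frac{\pi(u-1)}6\cot\frac{\pi(u-2)}6$, it satisfies
\begin{equation}\label{eq:E}
E(u+1)E(u-1)=E(u),\qquad E(3-u)=E(u).
\end{equation}
Both $\log E$ and $k$ are $O(e^{-\pi|\Im u|/3})$ away from the real axis. For bounded $u$ and $\Re y\to\infty$,
\begin{equation}\label{eq:Eexp}
\log E(u+iy)+\log E(u-iy)=4\sqrt3\sin(\pi u/3)\,e^{-\pi y/3}+O(|e^{-2\pi y/3}|).
\end{equation}

From now on $K$ may be complex, with $\Re K>0$. Note that $p^{5/12}=e^{-\pi K/6}$. Define
\[
E_K(u)=\prod_{m\in\Z}E(u+imK),\qquad k_K=\frac{E_K'}{E_K},\qquad
\beta_K(u)=\frac{E_{K/2}(u)}{E_{K/2}(u+\frac12)E_{K/2}(u-\frac12)}.
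\]
Then $E_K$ has period $iK$ and satisfies~\eqref{eq:E}. It follows that
\begin{equation}\label{eq:square}
E_K(u_j)^2=E_K(u_j-1).
\end{equation}
Put $K_*=1+1/|K|$ and, for a small constant $\eta>0$,
\[
\cK=\{K:|\Im K|<\min(\eta\Re K,4/3)\}.
\]

\begin{lemma}\label{lem:bounds}
If $\eta$ is small enough, the following hold for $K\in\cK$.
\begin{enumerate}
\item If $u$ has distance at least $c\min(1,|K|)$ from the zeros and poles of $E_K$, then $\big|\log|E_K(u)|\big|\le CK_*$.
\item If $\frac32\le a\le\frac74$ and $-\frac12\le b\le\frac12$, then $\log|E_K(a+iKb)|\ge cK_*e^{-\pi|b|\Re K/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The points $u+imK$ have imaginary parts spaced by $\Re K$, and the zeros and poles of $E$ are real. The two points closest to the real axis contribute $O(1+\log K_*)$ to $\log|E_K(u)|$. The other contributions are bounded by a Riemann sum of an integrable function, which is $O(K_*)$. This proves (1).

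For (2), note that
\[
|E(u)|^2=1+\frac{2\sqrt3\,\Re\sin(\pi u/3)}{|\sin(\pi u/3)-\sqrt3/2|^2}.
\]
Thus $\log|E(u)|\ge ce^{-\pi|\Im u|/3}$ when $\frac12\le\Re u\le\frac{11}4$. This applies to $u=a+iKb'$ for all $b'\in b+\Z$ with $|b'\Im K|\le1$. These terms sum to at least $cK_*e^{-\pi|b|\Re K/3}$, with $c$ independent of $\eta\le\frac12$. The remaining $b'$ satisfy
\[
|b'|\Re K>\max\Big(\frac1\eta,\frac34\Re K\Big)\ge\frac1{3\eta}+\frac{\Re K}2 .
\]
Their total contribution is at most $CK_*e^{-\pi/(9\eta)}e^{-\pi\Re K/6}$ in absolute value, which is negligible for small $\eta$.
\end{proof}

\subsection{The integral equation}
Let $\cC_K$ be the segment from $\frac74$ to $\frac74+iK$. Given $\delta_0,\delta_1\in\C$ and a continuous $iK$-periodic function $L$ on the line containing $\cC_K$, define
\begin{gather}
g(u)=\frac1{2\pi i}\int_{\cC_K}k_K(u-v)L(v)\,dv,\label{eq:g}\\
Y(u)=E_K(u)^{2N}\beta_K(u)\prod_{j=0,1}\frac{E_K(u-u_j+1)}{E_K(u-u_j+1+\delta_j)}\;e^{g(u)}.\label{eq:ansatz}
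\end{gather}
We consider the equations
\begin{equation}\label{eq:FP}
L=\log(1+1/Y)\ \text{ on }\cC_K,\qquad Y(u_0)=Y(u_1)=-1 .
\end{equation}

\begin{proposition}\label{prop:FP}
There is a constant $C_0$ such that, for $K$ in
\[
\cK_N=\{K\in\cK:N|p|^{5/12}>C_0\},
\]
equations~\eqref{eq:FP} have exactly one solution with $\|L\|_\infty,|\delta_0|,|\delta_1|<\min(1,|K|)/8$. It is holomorphic in $K$, and for $|b|\le\frac12$
\begin{equation}\label{eq:FPbounds}
|L(\tfrac74+iKb)|\le e^{-cNK_*e^{-\pi|b|\Re K/3}},\qquad|\delta_0|\le e^{-cNK_*},\qquad|\delta_1|\le e^{-cNK_*|p|^{5/12}}.
\end{equation}
Likewise,~\eqref{eq:TBA} has exactly one solution with $\|L\|_\infty,|\delta|<1/8$ if $|\arg r|<2\pi/9$ and $|r|>C_0$.
\end{proposition}
\begin{proof}
Regard $L$ as a function of $b\in\R/\Z$, and work in the open ball of radius $\rho=\min(1,|K|)/8$ for the maximum norm. Unfolding the sum that defines $k_K$ shows that $|g|\le C\|L\|_\infty$ on $\cC_K$ and at $u_0,u_1$. By Lemma~\ref{lem:bounds}(1),
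\[
|Y|\ge e^{-CK_*}|E_K|^{2N}\quad\text{on }\cC_K .
\]

At $u_j$, the zero of $\beta_K$ cancels the pole of $E_K(u-u_j+1)$, and $1/E_K(1+\delta_j)$ has a simple zero at $\delta_j=0$. Hence $Y(u_j)=\delta_jH_j$, where $H_j$ is a nonvanishing holomorphic function on the ball. Apply Lemma~\ref{lem:bounds}(1) on circles of radius $2\rho$ about these removable singularities. The maximum principle and~\eqref{eq:square} give
\[
|H_j|\ge e^{-CK_*}|E_K(u_j-1)|^N .
\]

The solutions of~\eqref{eq:FP} in the ball are the fixed points of the holomorphic map
\[
(L,\delta_0,\delta_1)\mapsto\big(\log(1+1/Y),\,-1/H_0,\,-1/H_1\big).
\]
If $C_0$ is large, Lemma~\ref{lem:bounds}(2) shows that the image satisfies~\eqref{eq:FPbounds} and lies in the closed ball of radius $\rho/4$. By Cauchy's estimate, the derivative of the map has norm at most $1/3$ on this smaller ball. So there is a unique fixed point. It is a locally uniform limit of iterates, and hence is holomorphic in $K$.

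The same argument applies to~\eqref{eq:TBA}, because $\Re(r\sin(\pi u/3))\ge c|r|\cosh(\pi\Im u/3)$ on $\cC$ and at $u=\frac52$.
\end{proof}

\subsection{Exact formulas}
In terms of the solution just constructed, put
\begin{equation}\label{eq:Phistar}
\Phi_N^*(K)=\sum_{j=0,1}\int_0^{\delta_j}k_K(3-u_j+v)\,dv-g(2).
\end{equation}
With $\hat E_K=\prod_{m\ne0}E(2+imK)$, define
\[
\Xi=\frac{6\sqrt3\,s'(0)s_1^2}{\pi s_2^3}\,\hat E_K,\qquad
\Theta=-\frac{12\sqrt3\,s'(0)s_2^7}{\pi s_1^8}\,\frac{\hat E_{K/2}}{E_{K/2}(5/2)^3}.
\]
These are holomorphic and nonzero for $\Re K>0$, and positive for real $K$. The residue of $E$ at $2$ is $-6\sqrt3/\pi$, so by~\eqref{eq:square}
\begin{equation}\label{eq:limits}
\Xi=-R\lim_{u\to2}\frac{E_K(u)}{h(u)},\qquad\Theta=-\frac1z\lim_{u\to2}\frac{\beta_K(u)}{P(u)}.
\end{equation}

Let $z_c=(5\sqrt5-11)/2$. We use a classical fact about the Rogers--Ramanujan continued fraction $R$; see~\cite{Duke,Joyce}. As a function of $i/K$, the activity $z=R^5$ is a Hauptmodul for $\Gamma_1(5)$, with values $0,\infty,z_c,-1/z_c$ at the cusps. This group has no elliptic elements, so $z$ is a covering map from the upper half-plane onto $\C\setminus\{0,z_c,-1/z_c\}$.

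It follows that $z$ increases from $0$ to $z_c$ as $K$ runs through $(0,\infty)$. It also follows that the inverse $x(z)$, defined near $z=0$, extends holomorphically with $|x|<1$ to
\[
\Omega=\C\setminus\big((-\infty,-1/z_c]\cup[z_c,\infty)\big).
\]
The product defining $s$ shows that $z$ is analytic at $p=0$, with
\begin{equation}\label{eq:zp}
z=z_c\big(1-5^{3/2}p+O(p^2)\big).
\end{equation}

\begin{proposition}\label{prop:exact}
The series $F$ and $S$ extend holomorphically to $\Omega$. For $K>0$,
\[
F=-\log\Xi,\qquad S=5\log\Xi+\log\Theta .
\]
For real $K\in\cK_N$ we have $\Phi_{2N-5}(z)=\Phi_N^*(K)$.
\end{proposition}
\begin{proof}
Fix a large $N$. Take $K>0$ very small, and let $Y$ and $\delta_j$ be as in Lemma~\ref{lem:small}. Put $L=\log(1+1/Y)$ on $\cC_K$. We first show that $Y$ has the form~\eqref{eq:ansatz}.

In the strip $\frac34\le\Re u\le\frac{11}4$, the zeros and poles of $Ph^{2N}$ are as follows. The factor $h^{2N}$ has poles of order $2N$ on $\{1,2\}+iK\Z$. The factor $P$ has simple poles on $\{1,2\}+\frac{iK}2\Z$ and double zeros on $\frac32+\frac{iK}2\Z$. The function $E_K^{2N}\beta_K$ has the same zeros and poles, together with simple zeros at $u_0$ and $u_1$. The product over $j$ in~\eqref{eq:ansatz} moves the latter to the zeros of $\lambda$.

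Let $\ell$ be the quotient of $Y$ by all the factors in~\eqref{eq:ansatz} except $e^g$. Then $\ell$ is periodic, holomorphic and nonzero on the strip. By~\eqref{eq:Y} and~\eqref{eq:E},
\[
\ell(u+1)\ell(u-1)=\ell(u)e^{L(u)}\quad\text{on }\cC_K .
\]
Comparing winding numbers shows that $\ell$ has winding number zero over a period. So it has a periodic logarithm $\tilde g$, whose branch can be chosen to make
\[
\tilde g(v+1)+\tilde g(v-1)-\tilde g(v)=L(v).
\]
Insert this into~\eqref{eq:g}, with $\frac74<\Re u<\frac{11}4$. Change variables in the first two terms, and shift their contours from $\cC_K\pm1$ back to $\cC_K$. The integrands then cancel, because $k_K(u+1)+k_K(u-1)=k_K(u)$. The only pole crossed is that of $k_K(u-v+1)$ at $v=u$, with residue $1$. Hence $g=\tilde g$.

Thus $(L,\delta_0,\delta_1)$ solves~\eqref{eq:FP}. Its norm is $o(K)$, so it is the solution of Proposition~\ref{prop:FP}. Let $u\to2$ in~\eqref{eq:ansatz}. By~\eqref{eq:limits} and Lemma~\ref{lem:small}(3), with $W=2N-5$,
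\begin{equation}\label{eq:match}
G_W(z)=-(W+5)\log\Xi-\log\Theta+\Phi_N^*(K).
\end{equation}
There is no ambiguity in the logarithm, since $\Phi_N^*\to0$ as $K\downarrow0$.

Both sides of~\eqref{eq:match} are analytic. It therefore holds for all real $K\in\cK_N$ such that $z$ is less than the radius of convergence of $F$. Fix a small $K$ and let $N\to\infty$. Then $\Phi_N^*\to0$ by~\eqref{eq:FPbounds}, and $\Phi_W\to0$. Comparison with~\eqref{eq:GW} gives the formulas for $F$ and $S$ when $K$ is small.

The functions $\log\Xi$ and $\log\Theta$ are holomorphic in $\Re K>0$, and we have shown that they agree with power series in $x$ near $x=0$. They are therefore holomorphic functions of $x$ in the unit disk. Composing with $x(z)$ extends $F$ and $S$ to $\Omega$. In particular the series converge for $|z|<z_c$, and the last claim follows from~\eqref{eq:GW} and~\eqref{eq:match}.
\end{proof}

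\begin{remark}
Put $[k]_m=\prod_{n\ge0}(1-x^{mn+k})(1-x^{mn+m-k})$ and $[0]_m=\prod_{n\ge1}(1-x^{mn})^2$. Writing $E_K$ as a product in $x$ gives
\[
\Xi=\frac{[0]_5[1]_5^2}{[2]_5^3}\,\frac{[2]_6[3]_6}{[0]_6[1]_6},\qquad
\Theta=\frac{[0]_5[2]_5^7}{[1]_5^8}\,\frac{[1]_{12}^3[4]_{12}[6]_{12}}{[0]_{12}[2]_{12}[5]_{12}^3}.
\]
The first formula is Baxter's. Together they give $S=4z^2+38z^3+\cdots$, in agreement with direct enumeration.
\end{remark}

\subsection{The scaling limit}

\begin{proposition}\label{prop:scaling}
Let $K\in\cK_N$ with $\Re K\ge1$, and put $r_N=8\sqrt3\,Np^{5/12}$. Then
\[
|N\Phi_N^*(K)|\le Ce^{-c|r_N|}.
\]
If $N\to\infty$ and $r_N\to r$ with $|\arg r|<2\pi/9$, then $2N\Phi_N^*(K)\to\varphi(r)$.
\end{proposition}
\begin{proof}
Parametrize $\cC_K$ from its midpoint, by
\[
v=\tfrac74+iK/2+iyK/\Re K,\qquad|y|\le\tfrac12\Re K .
\]
By~\eqref{eq:FPbounds} and the decay of $k$,
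\begin{equation}\label{eq:dom}
|L(v)|\le\exp(-c|r_N|e^{\pi|y|/3}),\qquad|k_K(2-v)|\le C|p|^{5/12}e^{\pi|y|/3}.
\end{equation}
The terms $j=0$ and $j=1$ in~\eqref{eq:Phistar} are $O(e^{-cN})$ and $O(|p|^{5/12}e^{-c|r_N|})$, respectively. Since $|r_N|\le CN$, the stated bound follows.

If $r_N\to r$, then $\Re K\to\infty$ while $\Im K$ stays bounded. By~\eqref{eq:Eexp}, locally uniformly in $u$,
\[
2N\log E_K(u+iK/2)\to r\sin\frac{\pi u}3,\qquad 2Nk_K(u+iK/2)\to\frac{\pi r}3\cos\frac{\pi u}3 .
\]
Also $E_K\to E$, $k_K\to k$, $\beta_K(u+iK/2)=\beta_K(u)\to\beta(u)$, and $\delta_0\to0$.

By~\eqref{eq:FP}, the functions $y\mapsto L(v)$ are equicontinuous on compact sets. The bound~\eqref{eq:dom} justifies passing to the limit in the integrals. So any subsequential limit of $(L,\delta_1)$ solves~\eqref{eq:TBA} and has norm at most $1/32$. By uniqueness, the whole sequence converges. Dominated convergence in~\eqref{eq:Phistar} now gives the limit $\varphi(r)$.
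\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{The mean}
By~\eqref{eq:Eexp},
\[
\log\hat E_K=6p^{5/6}+O(|p|^{5/3}),\qquad
\log\frac{E_{K/2}(5/2)}{E(5/2)}=2\sqrt3\,p^{5/12}+O(|p|^{5/6}).
\]
The factors of $\Xi$ and $\Theta$ that involve $s$ are analytic and nonzero at $p=0$. Hence, as $z\to z_c$ in $\Omega$,
\[
F=F(z_c)-6p^{5/6}+O(|p|),\qquad S=S(z_c)-6(\sqrt3-1)p^{5/12}+O(|p|^{5/6}),
\]
where $F(z_c)$ and $S(z_c)$ are finite. Using~\eqref{eq:zp} and the transfer theorem of Flajolet and Odlyzko~\cite{FO}, we obtain
\begin{equation}\label{eq:bn}
b_nz_c^n\sim\frac{5^{-1/4}}{\Gamma(1/6)}\,n^{-11/6},\qquad
b_nz_c^n\,\EE_n\Delta\sim\frac{5^{3/8}(\sqrt3-1)}{2\,\Gamma(7/12)}\,n^{-17/12}.
\end{equation}
Therefore $\alpha n^{-5/12}\EE_n\Delta\to2(3-\sqrt3)\Gamma(1/6)/\Gamma(7/12)$.

\subsection{An estimate away from the critical point}
To extract the coefficients of $\Phi_W$ we must also control it on the rest of the circle of convergence. It is convenient to use the variable $t=z/(1-z)$. Let $t_c=z_c/(1-z_c)$, and let $\cD$ be the closed disk in the $z$-plane defined by $|t|\le t_c$. It contains the disk $|z|\le z_c$.

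\begin{lemma}\label{lem:arc}
The function $\Phi_W$ extends holomorphically to the interior of $\cD$. For each $\eta_1>0$ there are $c,C$ such that $|\Phi_W(z)|\le Ce^{-cW}$ whenever $z\in\cD$ and $|z-z_c|\ge\eta_1$.
\end{lemma}
\begin{proof}
We use the standard recursion for hard-core gases; see~\cite{SS}. For finite $\Lambda$ and $v\in\Lambda$, put $\varrho(\Lambda,v)=Z_{\Lambda\setminus v}/Z_\Lambda$. Let $v_1,\dots,v_6$ be the neighbours of $v$, and let $\varrho_i=\varrho(\Lambda\setminus\{v,v_1,\dots,v_{i-1}\},v_i)$, with $\varrho_i=1$ if $v_i\notin\Lambda$. Then
\[
\varrho=\frac1{1-z\prod_i\varrho_i}=\frac{1+t}{1-q},\qquad q=t\Big(\prod_i\varrho_i-1\Big).
\]
By induction, $\varrho$ and $q$ are power series in $t$ with nonnegative coefficients, and these coefficients increase with $\Lambda$.

Since $F(z_c)<\infty$, Proposition~\ref{prop:DR} shows that every $Z_\Lambda$ is positive on $[0,z_c]$. Thus the series converge at $t_c$, and $q(t_c)<1$. If $v$ has a neighbour $v'\notin\Lambda$, the recursion for $(\Lambda\cup\{v'\},v')$, with $v$ listed first, gives $\varrho(\Lambda,v)\le1/z_c$ at $t_c$.

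Suppose that $\Lambda'\subset\Lambda$, and that the two sets agree within graph distance $m$ of $v$. Use primes for quantities defined with $\Lambda'$. Then
\[
q-q'=t\sum_i(\varrho_i-\varrho_i')\prod_{j<i}\varrho_j'\prod_{j>i}\varrho_j,\qquad
\varrho_i-\varrho_i'=\frac{(1+t)(q_i-q_i')}{(1-q_i)(1-q_i')}.
\]
All factors have nonnegative coefficients. Writing $\kappa=|1+t|/(1+t_c)$, induction on $m$ gives
\[
|(q-q')(t)|\le\kappa^m(q-q')(t_c)\le\kappa^m\qquad\text{for }|t|\le t_c .
\]
If $v$ has a neighbour outside $\Lambda$, it follows that $|\log\varrho-\log\varrho'|\le\kappa^m/z_c$.

Take $v=0$, and let $\Lambda$ increase to the set of sites that are lexicographically at least $0$. Let $\Lambda'$ be the part of $\Lambda$ in columns at most $l$, so that $m=\lfloor l/2\rfloor$ is allowed. By Proposition~\ref{prop:DR}, the coefficients of $\log\varrho-\log\varrho'$ converge to those of
\[
\sum_nb_n\PP_n(\Delta>l)z^n .
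\]
The coefficients in $t$ are nonnegative and are dominated by those of the limit of $\log\varrho-\log(1+t)$. That series converges at $t_c$, so the convergence is uniform on $\cD$.

Summing over $l\ge W$ gives $\Phi_W$. It has nonnegative coefficients in $t$, and it converges at $t_c$ because $S(z_c)<\infty$. Finally, $\kappa$ is bounded away from $1$ on the stated set.
\end{proof}

\subsection{The limit law}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $W=2N-5$. By~\eqref{eq:zp}, $p$ is a local coordinate at $z_c$. If $p_0$ is small, the interior points of $\cD$ near $z_c$ with $|p|<p_0$ have $|\arg p|<8\pi/15$, and so correspond to $K\in\cK$. Those that also satisfy $N|p|^{5/12}>C_0$ form a connected set which, when nonempty, meets the real axis. By Proposition~\ref{prop:exact} and the identity theorem, $\Phi_W=\Phi_N^*$ on this set.

Write $z=z_ce^{-\zeta/n}$. Cauchy's formula gives
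\begin{equation}\label{eq:cauchy}
b_nz_c^n\,\EE_n(\Delta-W)_+=\frac1{2\pi in}\int_{\zeta_0-i\pi n}^{\zeta_0+i\pi n}\Phi_W(z_ce^{-\zeta/n})e^\zeta\,d\zeta .
\end{equation}
Fix a small $\eta_1>0$. Suppose that $\zeta_0\le\eta_1n$ and that $W(\zeta_0/n)^{5/12}$ exceeds a large constant. On the part of the contour where $|\Im\zeta|\le\eta_1n$, equation~\eqref{eq:zp} and Proposition~\ref{prop:scaling} give
\begin{equation}\label{eq:near}
r_N=\alpha W(\zeta/n)^{5/12}\big(1+O(|\zeta|/n+1/W)\big),\qquad|W\Phi_W|\le Ce^{-cW|\zeta/n|^{5/12}}.
\end{equation}
By Lemma~\ref{lem:arc}, the rest of the contour contributes $O(e^{\zeta_0-cW})$.

\emph{The tail.} Write $W=an^{5/12}$. We may assume that $a$ is large and that $W\le2n$. Choose $\zeta_0=c_1a^{12/7}$, with $c_1$ a small constant. Then $\zeta_0\le4c_1n$ and $\zeta_0\le2c_1W$, and $W(\zeta_0/n)^{5/12}=c_1^{5/12}a^{12/7}$. The conditions above hold, and~\eqref{eq:cauchy} is at most
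\[
\frac C{nW}\exp\big((c_1-cc_1^{5/12})a^{12/7}\big)+Ce^{-cW/2}\le Cn^{-17/12}e^{-c'a^{12/7}}
\]
for some $c'>0$. By~\eqref{eq:bn}, $\EE_n(\Delta-W)_+\le Cn^{5/12}e^{-c'a^{12/7}}$. The tail bound follows, since $\PP_n(\Delta>2W)\le\EE_n(\Delta-W)_+/W$.

\emph{Convergence.} Fix $a>0$ and a large $\zeta_0$, and choose odd integers $W$ with $\alpha Wn^{-5/12}\to a$. By~\eqref{eq:near}, Proposition~\ref{prop:scaling} and dominated convergence,
\[
nW\,b_nz_c^n\,\EE_n(\Delta-W)_+\to\frac1{2\pi i}\int_{\zeta_0-i\infty}^{\zeta_0+i\infty}\varphi(a\zeta^{5/12})e^\zeta\,d\zeta .
\]
Now use~\eqref{eq:bn} and $5^{1/4}\alpha^2=48/5$. This shows that $\EE_n(\alpha n^{-5/12}\Delta-a)_+$ converges to the right side of~\eqref{eq:law}.

The tail bound makes every power of $n^{-5/12}\Delta$ uniformly integrable. Hence each subsequential limit satisfies~\eqref{eq:law}, which determines the law of a nonnegative random variable. This proves convergence in distribution and in all moments. The mean was computed above.
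\end{proof}

\section{An application to directed animals}\label{sec:app}

Following Dhar~\cite{Dhar}, call a finite set $\mathcal A\subset\Z^3$ containing $0$ a \emph{directed animal} if each of its points can be reached from $0$, within $\mathcal A$, by steps of the form $e_i$ or $e_i+e_j$ with $i\ne j$. Project along $(1,1,1)$, sending $e_1,e_2,e_3$ to unit vectors of $\T$ at mutual angles $2\pi/3$. Let $\Delta(\mathcal A)$ be the span of the projection.

\begin{corollary}
Let $\mathcal A_n$ be a uniformly random directed animal with $n$ sites. Then
\[
\alpha\,\big((1-z_c)/n\big)^{5/12}\,\Delta(\mathcal A_n)\to\Delta_\infty
\]
in distribution and in all moments.
\end{corollary}
\begin{proof}
We use the correspondence between animals and heaps of pieces~\cite{Dhar,V}. A \emph{pyramid} is a heap of hexagons with a unique minimal piece. Viennot's theorem states that $-\log Z_\Lambda$ is the sum of $z^n/n$ over the pyramids in $\Lambda$, where $n$ is the number of pieces. By Proposition~\ref{prop:DR}, the number of $n$-piece pyramids based at $0$ with span $l$ is therefore $nb_n\PP_n(\Delta=l)$.

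Merge each tower of consecutive pieces over one site into a single piece. This preserves the span and replaces $z$ by $t=z/(1-z)$. The resulting pyramids are in bijection with directed animals: each piece is sent to the lowest point of $\Z^3$ over its site that lies higher than the pieces it rests on. Hence
\[
\sum_{\mathcal A}t^{|\mathcal A|}=t(1+t)\frac d{dt}F\Big(\frac t{1+t}\Big),\qquad
\sum_{\mathcal A}(\Delta(\mathcal A)-W)_+\,t^{|\mathcal A|}=t(1+t)\frac d{dt}\Phi_W\Big(\frac t{1+t}\Big).
\]
The operator $t(1+t)\frac d{dt}$ sends a coefficient sequence $a_n$ to $na_n+(n-1)a_{n-1}$. So it suffices to find the coefficients of $F$ and $\Phi_W$ as series in $t$.

The function $F(t/(1+t))$ is holomorphic in $\{|t|<\frac12\}\setminus[t_c,\frac12)$, and the estimates on $\Phi_W$ were proved on $\cD=\{|t|\le t_c\}$. Section~\ref{sec:proof} therefore applies with Cauchy's formula taken in the $t$-plane. If $t=t_ce^{-\zeta/n}$, then
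\[
z=z_c\exp\big(-(1-z_c)\zeta/n+O(|\zeta|^2/n^2)\big).
\]
In the ratio of the two coefficients, the only change is that $n$ is replaced by $n/(1-z_c)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{PS} G.~Parisi and N.~Sourlas, Critical behavior of branched polymers and the Lee--Yang edge singularity, \emph{Phys. Rev. Lett.} 46 (1981), 871--874.
\bibitem{BI} D.~C. Brydges and J.~Z. Imbrie, Branched polymers and dimensional reduction, \emph{Ann. of Math.} 158 (2003), 1019--1039.
\bibitem{BI2} D.~C. Brydges and J.~Z. Imbrie, Dimensional reduction formulas for branched polymer correlation functions, \emph{J. Stat. Phys.} 110 (2003), 503--518.
\bibitem{KW} R.~Kenyon and P.~Winkler, Branched polymers, \emph{Amer. Math. Monthly} 116 (2009), 612--628.
\bibitem{H} T.~Helmuth, Dimensional reduction for generalized continuum polymers, arXiv:1605.09093.
\bibitem{HS} T.~Hara and G.~Slade, The number and size of branched polymers in high dimensions, \emph{J. Stat. Phys.} 67 (1992), 1009--1038.
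\bibitem{Baxter} R.~J. Baxter, \emph{Exactly Solved Models in Statistical Mechanics}, Academic Press, 1982, Chapter 14.
\bibitem{Dhar} D.~Dhar, Exact solution of a directed-site animals-enumeration problem in three dimensions, \emph{Phys. Rev. Lett.} 51 (1983), 853--856.
\bibitem{FB} P.~J. Forrester and R.~J. Baxter, Further exact solutions of the eight-vertex SOS model and generalizations of the Rogers--Ramanujan identities, \emph{J. Stat. Phys.} 38 (1985), 435--472.
\bibitem{BP} R.~J. Baxter and P.~A. Pearce, Hard hexagons: interfacial tension and correlation length, \emph{J. Phys. A} 15 (1982), 897--910.
\bibitem{Sk} E.~K. Sklyanin, Boundary conditions for integrable quantum systems, \emph{J. Phys. A} 21 (1988), 2375--2389.
\bibitem{BPO} R.~E. Behrend, P.~A. Pearce and D.~L. O'Brien, Interaction-round-a-face models with fixed boundary conditions: the ABF fusion hierarchy, \emph{J. Stat. Phys.} 84 (1996), 1--48.
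\bibitem{BDP} Z.~Bajnok, O.~el Deeb and P.~A. Pearce, Finite-volume spectra of the Lee--Yang model, arXiv:1412.8494.
\bibitem{OPB} D.~L. O'Brien, P.~A. Pearce and R.~E. Behrend, Surface free energies and surface critical behaviour of the ABF models with fixed boundaries, arXiv:cond-mat/9511081.
\bibitem{Z} Al.~B. Zamolodchikov, Thermodynamic Bethe ansatz in relativistic models: scaling 3-state Potts and Lee--Yang models, \emph{Nucl. Phys. B} 342 (1990), 695--720.
\bibitem{LMSS} A.~LeClair, G.~Mussardo, H.~Saleur and S.~Skorik, Boundary energy and boundary states in integrable quantum field theories, \emph{Nucl. Phys. B} 453 (1995), 581--618.
\bibitem{DPTW} P.~Dorey, A.~Pocklington, R.~Tateo and G.~Watts, TBA and TCSA with boundaries and excited states, \emph{Nucl. Phys. B} 525 (1998), 641--663.
\bibitem{Joyce} G.~S. Joyce, On the hard-hexagon model and the theory of modular functions, \emph{Phil. Trans. R. Soc. Lond. A} 325 (1988), 643--702.
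\bibitem{AJJMM} M.~Assis, J.~L. Jacobsen, I.~Jensen, J.-M. Maillard and B.~M. McCoy, Hard hexagon partition function for complex fugacity, arXiv:1306.6389.
\bibitem{MP} K.~M\'esz\'aros and A.~Postnikov, Branched polymers and hyperplane arrangements, \emph{Discrete Comput. Geom.} 50 (2013), 22--38.
\bibitem{Duke} W.~Duke, Continued fractions and modular functions, \emph{Bull. Amer. Math. Soc.} 42 (2005), 137--162.
\bibitem{FO} P.~Flajolet and A.~Odlyzko, Singularity analysis of generating functions, \emph{SIAM J. Discrete Math.} 3 (1990), 216--240.
\bibitem{SS} A.~D. Scott and A.~D. Sokal, The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma, \emph{J. Stat. Phys.} 118 (2005), 1151--1261.
\bibitem{V} G.~X. Viennot, Heaps of pieces, I: basic definitions and combinatorial lemmas, \emph{Lecture Notes in Math.} 1234, Springer, 1986, 321--350.
\end{thebibliography}

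\end{document}
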